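\documentclass{elsarticle}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{definition}{Definition}
\newcommand{\CT}{\operatorname{CT}}
\newcommand{\Area}{\operatorname{area}}
\newcommand{\St}{\mathcal S}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\begin{frontmatter}
\title{Fighting fish without a direction: the number and the area of flat disks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fighting fish are branching surfaces that grow in a fixed direction. Dropping the direction gives \emph{flat disks}: all the disks glued from unit squares with four squares around each inner vertex, also known as self-overlapping polygons. Our main result is the exact enumeration of flat disks by perimeter, for a family of lattices that includes the square and triangular ones.

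On the square lattice, we deduce that the number of flat disks of even perimeter $n$ is asymptotic to $8\pi\mu^{n-1}n^{-3}(\log n)^{-2}$, where $\mu=e^{4G/\pi}$ and $G$ is Catalan's constant. We also prove that the area of a uniform flat disk of perimeter $n$ is concentrated around $n(\log n)^2/(8\pi^2)$, to be compared with the order $n^{5/4}$ for fighting fish.
\end{abstract}
\end{frontmatter}

\section{Introduction}

Counting self-avoiding polygons on the square lattice is a long-standing open problem, and the classical solvable models impose convexity or a direction of growth. The fighting fish of Duchi, Guerrini, Rinaldi and Schaeffer~\cite{ff} keep a direction of growth but allow the surface to overlap itself. They have an algebraic generating function and an average area of order $n^{5/4}$, instead of the classical $n^{3/2}$. Duchi and Henriet~\cite{DH} enlarged the class to extended fighting fish, put these in bijection with Tamari intervals, and found the exponent $5/4$ again.

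It is natural to ask what happens when overlaps are allowed and no direction is imposed. The resulting surfaces, which we call flat disks, were proposed by Ferrari~\cite{Fe1,Fe2} as a lattice definition of flat Jackiw--Teitelboim gravity. He raised the question of their enumeration and predicted that the exponent of the area is $1$. Budd~\cite{Budd} enumerated a subclass, the rigid quadrangulations, through a bijection with labelled maps counted by Bousquet-M\'elou and Elvey Price~\cite{BMEP}. As far as we know, the growth constant and the typical area of the full class had not been determined.

In this paper we solve the full model. Cutting a flat disk into rows gives a nonlinear system that involves both a catalytic variable and its inverse. This system has an invariant, which reduces the count of flat disks to that of unconstrained closed walks (Theorem~\ref{main}). On the square lattice, we then obtain the generating functions of the first two moments of the area (Theorem~\ref{moments}), the asymptotic number of disks, and a law of large numbers for their area (Theorem~\ref{asym}). The growth constant $\mu=3.2099\ldots$ is that of the spanning trees of the square lattice~\cite{BP}. The area has Ferrari's exponent, with a squared logarithm as a correction.

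Our use of an invariant is in the spirit of Tutte's method~\cite{BBMR} and of Wiener--Hopf factorization. The counting formula also has a precedent in another language. Gluing a half-infinite cylinder to each edge of a flat disk gives a differential on the sphere with one zero and with simple poles of prescribed residues. Such differentials, or the polynomials that define them, were counted by Sugiyama~\cite{Su}, Gendron and Tahar~\cite{GT}, and Chen and Prado~\cite{CP}. Their results should provide a second proof of Corollary~\ref{formula}. We have not seen them applied to lattice polygons, and we do not use them.

\section{Flat disks}

\subsection{Fighting fish and flat disks}

A \emph{step set} is a finite set $\St\subset\mathbb Z^2$ each of whose elements is $E=(1,0)$, $W=(-1,0)$, an \emph{up step} $(j,1)$ or a \emph{down step} $(j,-1)$. The \emph{square} step set consists of $E$, $W$, $N=(0,1)$ and $S=(0,-1)$. Adding $V=(-1,1)$ and $-V$ gives the \emph{triangular} step set.

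\begin{definition}
A \emph{flat disk} with steps in $\St$ is a surface $D$ homeomorphic to a closed disk, obtained by gluing finitely many plane polygons along their sides by translations, such that:
\begin{itemize}
\item the total angle around every interior point is $2\pi$;
\item the boundary is divided by \emph{vertices} into \emph{edges}, and each edge, followed counterclockwise, is a translate of a step of $\St$.
\end{itemize}
Two flat disks are identified if there is a homeomorphism between them that preserves the vertices and is locally a translation. The \emph{perimeter} $|D|$ is the number of edges.
\end{definition}

There is no bound on the angle at a vertex. Since $D$ is simply connected, it has a \emph{developing map} $D\to\mathbb R^2$ that is locally a translation in the interior. We normalize it so that the vertices go to $\mathbb Z^2$. This map need not be injective.

For the square step set, pulling back the grid tiles $D$ by unit squares. Flat disks are then the quadrangulations with a simple boundary whose inner vertices have degree $4$, together with a choice of the east direction. In a fighting fish, an inner vertex appears only when a double gluing closes four cells around it. Hence non-empty fighting fish are flat disks with square steps. Likewise, non-empty extended fighting fish are flat disks with steps in $\{E,N,W,S,V\}$.

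A flat disk has no nontrivial automorphism. Indeed, an automorphism has a fixed point by Brouwer's theorem. It is the identity near this point if the point is interior, and on the edge leaving it otherwise. In both cases it is the identity everywhere.

We give each step $s$ a weight $x_s$, with $x_s=0$ for $s\notin\St$, and write $x^D$ for the product of the weights of the edges of $D$. We set
\[
F=\sum_D x^D,\qquad P=\sum_{s\in\St}x_su^{s_1}v^{s_2}=P_0(u)+P_+(u)v+P_-(u)v^{-1},\qquad Y=P_+P_-,
\]
so that $P_0=x_Eu+x_Wu^{-1}$. Our series are formal in the $x_s$, with coefficients that are Laurent polynomials in $u$ and $v$. We write $\CT$ for the constant term in $u$ and $v$, and $[f]_>$ and $[f]_<$ for the parts of $f$ with positive and negative powers of $u$. Finally, let $\Theta=\sum_s x_s\partial_{x_s}$, and let $\Theta_+$ be the same sum restricted to up steps.

\subsection{Recursive decomposition}

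A \emph{row} is a trapezoid of height $1$ whose right side is an up step and whose left side is a down step. Its top and bottom sides have integer lengths, and at most one of them is reduced to a point. They are divided into \emph{blocks} of positive integer lengths. A block is either an edge ($W$ on the top, $E$ on the bottom) or a \emph{seam}, which may have any length.

A \emph{tree of rows} is a finite set of rows in which every seam of a top side is glued to a seam of the same length of a bottom side, and conversely, in such a way that the gluings form a tree.

\begin{prop}\label{rows}
Gluing is a bijection between trees of rows and flat disks.
\end{prop}

\begin{proof}
Let $D$ be a flat disk, and consider its interior points of integer height. They form finitely many disjoint open horizontal segments. An endpoint of such a segment is a boundary point of integer height, and it cannot be inside a horizontal edge, so it is a vertex. The segments are therefore chords of integer length. Cutting along them splits $D$ into disks arranged in a tree.

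Each piece develops into a strip $k\le y\le k+1$, with its vertices on the two boundary lines. Its angles are at most $\pi$, since a larger sector would leave the strip. By the Gauss--Bonnet formula its boundary turns by $2\pi$ in total, so the piece is a convex polygon. It is thus a row.

Conversely, glue the rows of a tree one at a time. Each operation glues two disks along an arc, so it produces a disk. The points inside the arc get the angle $2\pi$. The endpoints of the arc stay on the boundary, and they never lie inside an arc glued later. The result is a flat disk whose chords are exactly the seams.
\end{proof}

Cutting a disk along a seam leaves an \emph{upper cap} above it and a \emph{lower cap} below it. A \emph{dressed top side} is a sequence, possibly empty, of edges $W$ and of seams carrying upper caps. A \emph{dressed bottom side} is a sequence of edges $E$ and of seams carrying lower caps.

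Let $A$ and $B$ be the generating functions of dressed top and bottom sides. Every edge has its weight, including the edges inside caps. A side of length $k$ has the additional weight $u^{-k}$ in $A$ and $u^k$ in $B$. The exponent of $u$ is thus the sum of the horizontal displacements of the edges.

\begin{prop}\label{system}
We have
\begin{gather}
\frac1A=1-x_Wu^{-1}-[YAB^2]_<\,,\qquad \frac1B=1-x_Eu-[YA^2B]_>\,,\label{sys}\\
\Theta_+F=\CT\,[Y(AB-1)]\,.\label{marked}
\end{gather}
\end{prop}

\begin{proof}
Consider an upper cap on a seam of length $k$, and go counterclockwise around the row that contains the seam. Starting from the right end of the seam, we meet a dressed bottom side, an up step, a dressed top side, a down step and a second dressed bottom side. Their total displacement is $-k$. Conversely, any five such objects with total displacement $-k<0$ determine a row, whose bottom side has length at least $k$. Upper caps are therefore counted by $[YAB^2]_<$, which gives the first equation. The second is symmetric.

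Every up step of a disk is the right side of exactly one row, so $\Theta_+F$ counts disks with a marked row. Such a disk consists of two steps and two dressed sides, not both empty, with total displacement $0$. This is \eqref{marked}.
\end{proof}

\section{The enumeration}

\subsection{An invariant of the decomposition}

The two equations \eqref{sys} control opposite halves of a single expression in the product $\Omega=AB$.

\begin{prop}\label{inv}
There is a series $\alpha$ in the $x_s$, with constant term $1$ and independent of $u$ and $v$, such that
\begin{equation}\label{quad}
\Omega^{-1}+Y\Omega=\alpha-P_0\,.
\end{equation}
Equivalently,
\begin{equation}\label{fact}
\alpha-P=\Omega^{-1}(1-P_+\Omega v)(1-P_-\Omega v^{-1})\,.
\end{equation}
\end{prop}

\begin{proof}
By the second equation of \eqref{sys}, the series $1/B+YA^2B+x_Eu$ has no positive power of $u$. Neither has $1/A$, and so neither has the product
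\[
\Omega^{-1}+Y\Omega+x_Eu/A\,.
\]
Since $1/A-1$ has only negative powers, $[u/A]_>=u$. Hence $[\Omega^{-1}+Y\Omega]_>=-x_Eu$. In the same way, the first equation gives $[\Omega^{-1}+Y\Omega]_<=-x_Wu^{-1}$. This proves \eqref{quad}, and \eqref{fact} follows by expanding the product.
\end{proof}

\subsection{Flat disks and closed walks}

Let $w_k=\CT P^k$ be the weighted number of closed walks of length $k$ starting at the origin. We have $w_1=0$, and $w_2/2$ counts the pairs of opposite steps, which can be seen as degenerate disks of perimeter $2$.

\begin{thm}\label{main}
For every step set, the series
\[
1+\frac{w_2}{2}+\sum_D(|D|-1)\,x^D
\]
is the unique series $\alpha$ with constant term $1$ such that $\CT\log(\alpha-P)=0$, that is,
\begin{equation}\label{mirror}
\log\alpha=\sum_{k\ge2}\frac{w_k}{k\,\alpha^k}\,.
\end{equation}
\end{thm}

\begin{proof}
Equation \eqref{mirror} determines $\alpha$ degree by degree. Let $\alpha$ be the series of Proposition~\ref{inv}. Taking logarithms in \eqref{fact} gives
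\[
[v^0]\log(\alpha-P)=-\log A-\log B\,,\qquad [v^{-1}]\log(\alpha-P)=-P_-\Omega\,.
\]
The series $\log A$ has only negative powers of $u$, and $\log B$ has only positive ones. Hence $\alpha$ satisfies \eqref{mirror}.

It remains to relate $\alpha$ to $F$. Set
\[
\Phi=1-\alpha+\alpha\log\alpha+\sum_{k\ge2}\frac{w_k\,\alpha^{1-k}}{k(k-1)}\,.
\]
By \eqref{mirror}, the partial derivative of this expression with respect to $\alpha$ vanishes. When we differentiate $\Phi$, we may therefore treat $\alpha$ as a constant. From $\Theta w_k=kw_k$ and \eqref{mirror} we get
\[
(\Theta-1)\Phi=\alpha-1\,.
\]
From $\Theta_+w_k=k\CT[P_+vP^{k-1}]$ and $\CT[P_+v]=0$ we get
\[
\Theta_+\Phi=-\CT[P_+v\log(\alpha-P)]=\CT[Y\Omega]=\Theta_+(F+w_2/2)\,,
\]
where the last equality uses \eqref{marked} and $\Theta_+w_2/2=\CT Y$.

Since $\Theta$ and $\Theta_+$ commute, $\Theta_+$ annihilates
\[
\Gamma=(\Theta-1)(F+w_2/2-\Phi)=(\Theta-1)(F+w_2/2)-(\alpha-1)\,.
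\]
So $\Gamma$ does not depend on the weights of the up steps, and we may set them to $0$. Then $F=Y=0$ and $w_2/2=x_Ex_W$. Moreover $\Omega^{-1}=(1-x_Eu)(1-x_Wu^{-1})$, so that $\alpha=1+x_Ex_W$ by \eqref{quad}. Thus $\Gamma=0$, as claimed.
\end{proof}

\begin{cor}\label{formula}
For $n\ge3$, the weighted number of flat disks of perimeter $n$ is
\[
\sum_{|D|=n}x^D=-\frac1{(n-1)^2}\,[R^n]\exp\Big(-(n-1)\sum_{k\ge2}\frac{w_k}{k}R^k\Big)\,.
\]
\end{cor}

\begin{proof}
Replace each $x_s$ by $tx_s$, and set $R=t/\alpha$ and $L(R)=\sum_k w_kR^k/k$. Then \eqref{mirror} reads $R=te^{-L(R)}$. By Lagrange inversion,
\[
[t^n]\alpha=[t^{n-1}]R^{-1}=-\frac1{n-1}[R^n]e^{-(n-1)L(R)}\,.\qedhere
\]
\end{proof}

For square steps with unit weights, $w_{2k}=\binom{2k}{k}^2$, and the numbers of flat disks of perimeter $4,6,8,10,12$ are
\[
1,\ 2,\ 7,\ 32,\ 172\,.
\]
At perimeter $10$ they are the $28$ self-avoiding polygons and the four $2\times2$ squares with a slit. For triangular steps, the numbers for perimeter $3,4,5,6$ are $2,3,6,15$.

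\section{The square lattice: area and asymptotics}

From now on the steps are square and all have weight $t$. For even $n\ge4$, let $N_n$ be the number of flat disks of perimeter $n$, and let
\[
N_n^{(j)}=\sum_{|D|=n}\Area(D)^j\,.
\]
We write $\bar f(u)=f(1/u)$. By the half-turn symmetry, $A=\bar B$.

\subsection{The generating functions of the area}

We use the variable $z=\alpha/t$. By \eqref{quad}, the series $\omega=t\Omega$ satisfies
\[
\omega+\omega^{-1}=\xi\,,\qquad\text{where }\xi=z-u-u^{-1}.
\]
Let $g=1/(\omega^{-1}-\omega)$, so that $g^2=1/(\xi^2-4)$ and $d\log\omega=-g\,d\xi$. We set
\[
a_k=[u^k]\,g\,,\qquad b_k=[u^k]\,\omega g\,.
\]
The factorization $\xi-v-v^{-1}=\omega^{-1}(1-\omega v)(1-\omega v^{-1})$ shows that $a_k$ and $b_k$ are the coefficients of $u^k$ and $u^kv$ in $(z-u-u^{-1}-v-v^{-1})^{-1}$. They are values of the Green function of the lattice. In particular,
\[
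a_0=\sum_{k\ge0}\binom{2k}{k}^2z^{-2k-1},\qquad a_1=b_0=\frac{za_0-1}{4}\,,\qquad b_1=\sum_{k\ge1}\binom{2k}{k}\binom{2k}{k-1}z^{-2k-1}.
\]

Since $\log B=[\log\Omega]_>$, the logarithmic derivative $\eta=u\partial_uB/B$ is
\begin{equation}\label{eta}
\eta=[(u-u^{-1})g]_>=\sum_{k\ge1}(a_{k-1}-a_{k+1})u^k.
\end{equation}
We finally define
\[
h=[\omega\eta]_>\,,\qquad H=h+\bar h\,,\qquad c=\CT[gH]/a_0\,.
\]
A prime denotes the derivative with respect to $z$.

\begin{thm}\label{moments}
We have $\sum_nN_n^{(1)}t^n=t\,Q(z)$ and $\sum_nN_n^{(2)}t^n=t\,M(z)$, where
\[
Q=\CT[\omega\eta]\,,\qquad M=\CT[\omega\eta\bar\eta]+\CT[g(H-c)^2]\,.
\]
Moreover, $Q'=-(a_1^2+a_0b_1)$.
\end{thm}

\begin{proof}
Give each unit square a weight $q$, and write $B=\sum_kB_ku^k$. Rows are now rectangles, so the proof of Proposition~\ref{system} gives
\begin{equation}\label{qsys}
\frac1{B(u)}=1-tu-t^2\,[\bar B(u)^2B(qu)]_>\,,\qquad q\partial_qF=t^2\sum_kkq^kB_k^2\,.
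\end{equation}
At $q=1$, the second equation gives $t^2\CT[\Omega\eta]=tQ$ for the first moment.

Let $\beta=q\partial_qB/B$ at $q=1$. It has only positive powers of $u$. Differentiating the second equation of \eqref{qsys} gives
\begin{equation}\label{second}
\sum_nN_n^{(2)}t^n=t\CT[\omega\eta\bar\eta]+2t\CT[h\bar\beta]\,.
\end{equation}
To find $\beta$, divide the first equation of \eqref{qsys} by $\bar B$, as in Proposition~\ref{inv}. This yields
\[
\big[(B\bar B)^{-1}+t^2\bar B(u)B(qu)\big]_>=-tu\,.
\]
Its derivative at $q=1$ is $[(\beta+\bar\beta)/g]_>=h$. The series $(\beta+\bar\beta)/g$ is invariant under $u\mapsto1/u$, so it differs from $H$ by a series independent of $u$. The condition $\CT[\beta+\bar\beta]=0$ then forces $\beta+\bar\beta=g(H-c)$. Therefore
\[
2\CT[h\bar\beta]=\CT[(H-c)(\beta+\bar\beta)]=\CT[g(H-c)^2]\,,
\]
and \eqref{second} becomes $tM$.

For the last claim, let $\eta_k$ and $\omega_k$ be the coefficients of $u^k$ in $\eta$ and $\omega$, so that $Q=\sum_{k\ge1}\eta_k\omega_k$. The relation $d\log\omega=-g\,d\xi$ gives
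\[
\eta_k'=-ka_k\,,\qquad\omega_k'=-b_k\,,\qquad k\omega_k=b_{k-1}-b_{k+1}\,.
\]
With \eqref{eta}, we obtain a telescoping sum:
\[
-Q'=\sum_{k\ge1}\big(a_k(b_{k-1}-b_{k+1})+b_k(a_{k-1}-a_{k+1})\big)=a_1b_0+a_0b_1\,.\qedhere
\]
\end{proof}

For instance $Q=z^{-3}+10z^{-5}+107z^{-7}+\cdots$, which gives the total areas $1,4,22$ for the perimeters $4,6,8$.

\subsection{Singular behavior}

For $z\in\mathbb C\setminus[-4,4]$ and $u=e^{i\theta}$, we have $\xi\notin[-2,2]$. We take for $\omega$ the root with $|\omega|<1$. It is analytic in $z$, and in $u$ near the unit circle. The function $a_0$ is the Stieltjes transform of a probability measure on $[-4,4]$, so it does not vanish. Hence all the series of Theorem~\ref{moments} are expansions at infinity of functions analytic on $\mathbb C\setminus[-4,4]$. The functions $a_0$, $Q$ and $M$ are odd, because perimeters are even.

We also define
\[
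m(z)=\frac1{4\pi^2}\int_{-\pi}^{\pi}\!\int_{-\pi}^{\pi}\log(z-2\cos\theta-2\cos\varphi)\,d\theta\,d\varphi\,.
\]
Then $m'=a_0$, the function $e^{m}$ is odd and analytic on $\mathbb C\setminus[-4,4]$, and Theorem~\ref{main} says that $e^{m(z)}=1/t$. We use the classical evaluation (see~\cite{Ka,BP})
\[
m(4)=\frac{4G}{\pi}=\log\mu\,,\qquad G=\sum_{k\ge0}\frac{(-1)^k}{(2k+1)^2}\,.
\]

Let $\ell=-\log(z-4)$. All the estimates below are for $z\to4$, uniformly in each sector $|\arg(z-4)|\le\pi-\varepsilon$.

\begin{prop}\label{local}
We have $m(z)-\log\mu\sim(z-4)\ell/(4\pi)$, and
\[
\Big(\frac1{a_0}\Big)'\sim\frac{4\pi}{(z-4)\,\ell^2}\,,\qquad
\Big(\frac{Q'}{a_0}\Big)'\sim\frac1{2\pi(z-4)}\,,\qquad
M'\sim-\frac{\ell^2}{16\pi^3(z-4)}\,.
\]
\end{prop}

\begin{proof}
We have $a_0=z^{-1}{}_2F_1(\frac12,\frac12;1;16/z^2)$. By the logarithmic expansion of this function at $1$~\cite[15.8.10]{DLMF}, $a_0=f_1\ell+f_2$, where $f_1$ and $f_2$ are analytic at $4$ and $f_1(4)=1/(4\pi)$. Thus
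\begin{equation}\label{a0}
a_0=\frac{\ell}{4\pi}+O(1)\,,\qquad a_0'\sim-\frac1{4\pi(z-4)}\,.
\end{equation}
This gives the estimates for $m$ and $(1/a_0)'$.

\medskip\noindent\emph{The first moment.} In a sector we have
\begin{equation}\label{sector}
|z-4+y|\asymp|z-4|+y\qquad\text{for }y\ge0\,.
\end{equation}
The difference $a_0-b_1$ is the mean of $(1-\cos\theta\cos\varphi)/(z-2\cos\theta-2\cos\varphi)$. This integrand is bounded, by \eqref{sector} and the inequality $1-\cos\theta\cos\varphi\le2-\cos\theta-\cos\varphi$. So $a_0-b_1$ has a finite limit. Also $a_0-a_1\to1/4$. Theorem~\ref{moments} now gives $Q'/a_0=-2a_0+C+o(1)$ for some constant $C$. By Cauchy's estimate in a slightly larger sector, the derivative of the error term is $o(1/|z-4|)$. The estimate for $(Q'/a_0)'$ follows from \eqref{a0}.

\medskip\noindent\emph{The second moment.} Let $\kappa=|z-4|^{1/2}$ and $r=|\theta|+\kappa$, for $\theta\in[-\pi,\pi]$. By \eqref{sector}, $|\xi-2|\asymp r^2$, while $|\xi+2|\asymp1$. We have $g'=-\xi g^3$, $\omega'=-\omega g$ and $(1-\omega)^2=\omega(\xi-2)$. On functions of $\xi$, the derivative $\partial_\theta$ equals $2\sin\theta\,\partial_z$. Hence
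\[
g=O(r^{-1}),\quad g'=O(r^{-3}),\quad 1-\omega=O(r),\quad \omega'=O(r^{-1}),\quad \partial_\theta\omega=O(1)\,.
\]
The function $\phi=(u-u^{-1})g$ therefore satisfies
\[
\phi=O(1),\qquad\partial_\theta\phi=O(r^{-1}),\qquad\phi'=O(r^{-2})\,.
\]
Let $\|\cdot\|$ be the $L^2$ norm in $\theta$. The projection $[\,\cdot\,]_>$ does not increase it. Since $\eta=[\phi]_>$ and $h=[\omega\eta]_>$, we get $\|\eta\|=O(1)$ and
\begin{equation}\label{norms}
\|\partial_\theta\eta\|+\|\partial_\theta H\|=O(\kappa^{-1/2})\,,\qquad\|\eta'\|+\|H'\|=O(\kappa^{-3/2})\,.
\end{equation}

We claim that
\begin{equation}\label{bounded}
H=\eta+\bar\eta+O(1)\qquad\text{uniformly in }\theta\,.
\end{equation}
As $\partial_\theta\phi$ has no constant term, we have $(1-u)\partial_\theta\eta=[(1-u)\partial_\theta\phi]_>$, whose norm is $O(1)$. Together with \eqref{norms}, this gives $\|r\,\partial_\theta\eta\|=O(1)$. Hence $\|\partial_\theta((1-\omega)\eta)\|=O(1)$. So $\eta-h=[(1-\omega)\eta]_>$ has mean zero and a derivative bounded in $L^2$. It is therefore uniformly bounded, which proves \eqref{bounded}.

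By \eqref{eta}, two more sums telescope:
\[
\eta(1)=a_0+a_1\,,\qquad \CT[g(\eta+\bar\eta)]=2\sum_{k\ge1}a_k(a_{k-1}-a_{k+1})=2a_0a_1\,.
\]
Let $H_0$ be the value of $H$ at $\theta=0$. Since $\int|g|\,d\theta=O(|\ell|)=O(|a_0|)$, Equation~\eqref{bounded} gives $H_0=2(a_0+a_1)+O(1)$ and $c=2a_1+O(1)$. Thus
\begin{equation}\label{gap}
H_0-c=2a_0+O(1)\,,\qquad H-H_0=O\big((|\theta|/\kappa)^{1/2}\big)\,,
\end{equation}
where the second bound follows from \eqref{norms} and the Cauchy--Schwarz inequality.

We now differentiate $M$. The term in $c'$ vanishes because $\CT[g(H-c)]=0$, so
\[
M'=\big(\CT[\omega\eta\bar\eta]\big)'+2\CT[g(H-c)H']+\CT[g'(H-c)^2]\,.
\]
The first term is $O(\kappa^{-3/2})$ by \eqref{norms}. By \eqref{gap} we have $\|g(H-c)\|=O(|\ell|\kappa^{-1/2})$, so the second term is $O(|\ell|\kappa^{-2})$. For the third term, note that
\[
\int r^{-3}(|\theta|/\kappa)^{p}\,d\theta=O(\kappa^{-2})\qquad\text{for }p=\tfrac12\text{ and }p=1\,.
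\]
By \eqref{gap}, this term is therefore $a_0'(H_0-c)^2+O(|\ell|\kappa^{-2})$. Altogether
\[
M'=4a_0^2a_0'+O(|\ell|/|z-4|)\,,
\]
and we conclude with \eqref{a0}.
\end{proof}

\subsection{Asymptotics}

For $f$ analytic on $\mathbb C\setminus[-4,4]$, we set
\[
I_n[f]=\frac1{2\pi i}\oint f(z)\,e^{(n-1)m(z)}\,dz\,,
\]
along a counterclockwise contour around $[-4,4]$. The next statement adapts the Hankel contour method of singularity analysis~\cite[Chapter VI]{FS} to these integrals.

\begin{prop}\label{transfer}
Suppose that $f$ is even and that $f(z)\sim C\ell^p/(z-4)$, with $C\ne0$ and $p\in\mathbb Z$. Then $I_n[f]\sim2C(\log n)^p\mu^{n-1}$ as $n\to\infty$ through even values.
\end{prop}

\begin{proof}
Fix a small $\delta>0$ and let $\varepsilon_n=4\pi/(n\log n)$. The integrand is odd, so $I_n[f]$ is twice the integral over the right half of a symmetric contour. We take this half to consist of:
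\begin{itemize}
\item the two horizontal segments from $\pm i\delta$ to $4-\delta\pm i\delta$;
\item the two rays $\arg(z-4)=\pm3\pi/4$, for $\varepsilon_n\le|z-4|\le\delta\sqrt2$;
\item the arc $|z-4|=\varepsilon_n$ that joins the rays to the right of $4$.
\end{itemize}
By Proposition~\ref{local}, if $\delta$ is small enough, then on the rays
\begin{equation}\label{ray}
\Re m(z)-\log\mu\le-\frac1{8\pi}\,|z-4|\log\frac1{|z-4|}<0\,.
\end{equation}

We show that $\Re m<\log\mu$ on the horizontal segments too. Jensen's inequality gives $\Re m(z)\le\frac12\log(|z|^2+4)$. As $\mu^2>10$, this settles the case $0\le\Re z\le2$. If $\Re z\ge2$, then $\Re\xi\ge0$, so the quantity
\[
|\xi-2|+|\xi+2|=2(|\omega|+|\omega|^{-1})
\]
increases with $\Re z$ along a segment. Then so does $\Re m$, which is the mean over $\theta$ of $-\log|\omega|$. It is thus bounded by its value at the end of the segment, where \eqref{ray} applies.

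The horizontal segments contribute an exponentially small multiple of $\mu^n$. By \eqref{ray}, the parts of the rays with $|z-4|\ge n^{-1/2}$ contribute $O(\mu^ne^{-\sqrt n})$.

On the rest of the contour, put $z=4+\varepsilon_ns$. For fixed $s$,
\[
(n-1)(m(z)-\log\mu)\to s\,,\qquad(\log n)^{-p}f(z)\,dz\to C\,\frac{ds}{s}\,.
\]
On this part $|\ell|\asymp\log n$. So \eqref{ray} bounds the rescaled integrand on the rays by $O(e^{-c_1|s|})$, for some $c_1>0$, and it is bounded on the arc. We conclude by dominated convergence and Hankel's formula $\frac1{2\pi i}\int e^s\,ds/s=1$.
\end{proof}

\begin{thm}\label{asym}
Let $\mu=e^{4G/\pi}$. As $n\to\infty$ through even values, the number of flat disks of perimeter $n$ on the square lattice satisfies
\[
N_n\sim\frac{8\pi\,\mu^{n-1}}{n^3(\log n)^2}\,.
\]
If $D_n$ is a uniform flat disk of perimeter $n$, then
\[
\frac{\Area(D_n)}{n(\log n)^2}\longrightarrow\frac1{8\pi^2}
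\]
in $L^2$, and hence in mean and in probability.
\end{thm}

\begin{proof}
Since $1/t=e^{m(z)}$, Lagrange inversion takes the form $[t^{n-1}]f(z)=-I_n[f']/(n-1)$. We apply it to $f=z=\alpha/t$, to $f=Q$ and to $f=M$. Since $m'=a_0$, integration by parts gives $I_n[f]=-I_n[(f/a_0)']/(n-1)$. Theorems~\ref{main} and~\ref{moments} therefore yield
\[
N_n=\frac{I_n[(1/a_0)']}{(n-1)^3}\,,\qquad
N_n^{(1)}=\frac{I_n[(Q'/a_0)']}{(n-1)^2}\,,\qquad
N_n^{(2)}=-\frac{I_n[M']}{n-1}\,.
\]
The three functions in brackets are even. By Propositions~\ref{local} and~\ref{transfer},
\[
N_n\sim\frac{8\pi\,\mu^{n-1}}{n^3(\log n)^2}\,,\qquad
N_n^{(1)}\sim\frac{\mu^{n-1}}{\pi n^2}\,,\qquad
N_n^{(2)}\sim\frac{(\log n)^2\mu^{n-1}}{8\pi^3n}\,.
\]
Hence $N_n^{(1)}/N_n\sim n(\log n)^2/(8\pi^2)$, and $N_n^{(2)}/N_n$ is asymptotic to the square of this quantity. This is the convergence in $L^2$.
\end{proof}

Unlike the series of fighting fish, the series of flat disks is not algebraic.

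\begin{cor}
The series $F=\sum_nN_nt^n$ is differentially algebraic but not D-finite.
\end{cor}

\begin{proof}
As $m'=a_0$ is D-finite, $t=e^{-m(z)}$ is a differentially algebraic function of $1/z$. This property passes to the inverse function, then to $\alpha=tz$, and then to $F$ by Theorem~\ref{main}.

Suppose that $F$ is D-finite. Then so is $K(t)=\sum_nn^2N_nt^n$. A convergent D-finite series with integer coefficients is a $G$-function, and by theorems of Andr\'e, Chudnovsky and Katz its singularities are regular with rational exponents (see~\cite{Ga}). So, as $t$ increases to $1/\mu$, the difference $K(1/\mu)-K(t)$ would be asymptotic to a multiple of $(1-\mu t)^\sigma|\log(1-\mu t)|^j$ with $\sigma\in\mathbb Q$ and $j\ge0$. By Theorem~\ref{asym}, it is instead of order $1/|\log(1-\mu t)|$.
\end{proof}

\section{Final comments}

Our asymptotic results are proved for the square lattice only. We expect the orders $n^{-3}(\log n)^{-2}$ and $n(\log n)^2$ to hold for other step sets, and also when the angles at the vertices are bounded by $3\pi/2$. We have not solved \eqref{qsys} for general $q$. Theorem~\ref{main} also calls for a bijection between flat disks and closed walks, which might explain why the spanning tree constant appears.

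The equation $\CT\log(\alpha-P)=0$ is known in mirror symmetry. It is the normalization condition of Gross and Siebert~\cite{GS} for toric Calabi--Yau threefolds, and its solution is related to open Gromov--Witten invariants~\cite{CLL}. Square steps correspond to local $\mathbb P^1\times\mathbb P^1$, and the steps $\{E,V,S\}$ to local $\mathbb P^2$. Theorem~\ref{main} interprets the coefficients of these series as numbers of lattice polygons. For $\{E,V,S\}$, the numbers of flat disks of perimeter $3,6,\dots,18$ are
\[
1,\ 1,\ 4,\ 26,\ 217,\ 2110\,.
\]
These agree with the first counts of plane rational curves with a maximal local tangency, computed by McDuff and Siegel~\cite{MS}.

We end with an observation for which we have no explanation. For small $n$, Tamari intervals, and hence extended fighting fish, count the alternating diagonal harmonics of $S_n$ in three sets of variables~\cite{BPR}. Take the Schur expansions of these alternants listed in~\cite{BPR} for $n\le5$, and add for $n=5$ the term $s_{1111}$, which vanishes in three variables. Evaluating them in four variables at $(1,1,1,1)$ gives $1,4,26,217,2110$. These are the numbers of flat disks with steps $\{E,V,S\}$ and perimeter $3n+3$. We make no claim for larger $n$, but flat disks may play for four sets of variables the role that fish play for three.

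\begin{thebibliography}{99}
\bibitem{BPR} F.~Bergeron, L.-F.~Pr\'eville-Ratelle, Higher trivariate diagonal harmonics via generalized Tamari posets, J. Comb. 3 (2012) 317--341.
\bibitem{BBMR} O.~Bernardi, M.~Bousquet-M\'elou, K.~Raschel, Counting quadrant walks via Tutte's invariant method, Comb. Theory 1 (2021).
\bibitem{BMEP} M.~Bousquet-M\'elou, A.~Elvey Price, The generating function of planar Eulerian orientations, J. Combin. Theory Ser. A 172 (2020).
\bibitem{Budd} T.~Budd, Discrete flat disks: rigid quadrangulations, preprint (2025).
\bibitem{BP} R.~Burton, R.~Pemantle, Local characteristics, entropy and limit theorems for spanning trees and domino tilings via transfer-impedances, Ann. Probab. 21 (1993) 1329--1371.
\bibitem{CLL} K.~Chan, S.-C.~Lau, N.~C.~Leung, SYZ mirror symmetry for toric Calabi--Yau manifolds, J. Differential Geom. 90 (2012) 177--250.
\bibitem{CP} D.~Chen, M.~Prado, Counting differentials with fixed residues, preprint (2023).
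\bibitem{ff} E.~Duchi, V.~Guerrini, S.~Rinaldi, G.~Schaeffer, Fighting fish, J. Phys. A 50 (2017) 024002.
\bibitem{DH} E.~Duchi, C.~Henriet, A bijection between Tamari intervals and extended fighting fish, arXiv:2206.04375.
\bibitem{Fe1} F.~Ferrari, Jackiw--Teitelboim gravity, random disks of constant curvature, self-overlapping curves and Liouville CFT$_1$, preprint (2024).
\bibitem{Fe2} F.~Ferrari, Random disks of constant curvature: the lattice story, preprint (2024).
\bibitem{FS} P.~Flajolet, R.~Sedgewick, Analytic Combinatorics, Cambridge University Press, 2009.
\bibitem{Ga} S.~Garoufalidis, $G$-functions and multisum versus holonomic sequences, Adv. Math. 220 (2009) 1945--1955.
\bibitem{GT} Q.~Gendron, G.~Tahar, Isoresidual fibration and resonance arrangements, Lett. Math. Phys. 112 (2022).
\bibitem{GS} M.~Gross, B.~Siebert, Local mirror symmetry in the tropics, Proceedings of the International Congress of Mathematicians, Seoul, 2014.
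\bibitem{Ka} P.~W.~Kasteleyn, The statistics of dimers on a lattice I, Physica 27 (1961) 1209--1225.
\bibitem{MS} D.~McDuff, K.~Siegel, Counting curves with local tangency constraints, J. Topol. 14 (2021) 1176--1242.
\bibitem{DLMF} NIST Digital Library of Mathematical Functions, Chapter 15.
\bibitem{Su} T.~Sugiyama, The moduli space of polynomial maps and their fixed-point multipliers: II, Ergodic Theory Dynam. Systems 43 (2023).
\end{thebibliography}
\end{document}
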